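\documentclass[final,leqno]{siamltex}
\usepackage{amsmath,amssymb}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\EP}{{\rm EP}}
\newcommand{\VIP}{{\rm VIP}}
\newcommand{\dd}{{\rm d}}

\title{Identity Testing Reduces to the Null Cone of Cubic Forms: An Equilibrium Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the null cone problem for cubic forms and for tensors of order three, and prove that polynomial identity testing for arithmetic circuits reduces to both in deterministic polynomial time. In particular, symbolic determinant identity testing reduces to a null cone problem. This possibility was left open by the theorem of Makam and Wigderson that singular tuples of matrices do not form a null cone. The proof encodes a circuit in an equilibrium problem on a small totally geodesic submanifold of a Hadamard manifold, and carries its solutions to the whole manifold by way of a variational inequality. As applications, placing either null cone problem in P, or even in NP, would imply circuit lower bounds, and the singular tuples form an affine section of a null cone of polynomial dimension. Hardness results for moment polytopes and asymptotic slice rank also follow.
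\end{abstract}

\begin{keywords}
null cone, tensor scaling, polynomial identity testing, equilibrium problem, variational inequality, Hadamard manifold
\end{keywords}

\begin{AMS}
Primary, 68Q17; Secondary, 14L24, 90C25
\end{AMS}

\section{Introduction}

Let $G$ be a complex reductive group acting linearly on a finite-dimensional Hermitian space. The null cone problem, NCP for short, asks whether a given vector $T$ satisfies
\begin{equation}\label{NCP}
\inf_{g\in G}\|g\cdot T\|=0.
\end{equation}
Such vectors are called unstable, and they form the null cone. The notion goes back to Hilbert and underlies geometric invariant theory \cite{MFK}. By the work of Kempf and Ness \cite{KN}, \eqref{NCP} is a question about a convex function on a Hadamard manifold. Special cases include linear programming, bipartite matching and non-commutative rank; see \cite{BFGOWW}.

For the left-right action on tuples of matrices, NCP is solvable in deterministic polynomial time \cite{GGOW,IQS}. Extending this to other actions is a main goal of the program of \cite{BFGOWW}. The basic unresolved cases are $\SL_n$ acting on cubic forms and $\SL_n^3$ acting on tensors of order three. The scaling algorithm of \cite{BGOWW} decides the latter in exponential time; see \cite{HNW,DSW} for later optimization methods. Several obstacles to doing better are known. Derksen and Makam \cite{DM} proved exponential degree bounds for the invariants. Franks and Reichenbach \cite{FR} proved that margins can be exponentially small and approximate minimizers exponentially far away. Criscitiello, Nieuwboer and Walter \cite{CNW} gave an obstruction to interior-point methods. Each of these results concerns a particular family of methods. Orbit closure containment is NP-hard \cite{BILPS}, but that is a more general problem than NCP.

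One motivation for this program is polynomial identity testing. Let ${\rm SING}_{N,r}$ be the variety of $r$-tuples of $N\times N$ matrices such that
\begin{equation}\label{SDIT}
\det(t_1A_1+\dots+t_rA_r)=0\quad\mbox{for all }t\in\IC^r.
\end{equation}
Deciding \eqref{SDIT} is the symbolic determinant identity testing problem, SDIT. A deterministic polynomial-time algorithm for it would imply circuit lower bounds \cite{KI}. Since the non-commutative version of SDIT is a null cone problem, Makam and Wigderson \cite{MW} asked whether null cone algorithms can be used for SDIT itself. They proved that, for $N,r\ge3$, the variety ${\rm SING}_{N,r}$ is not the null cone of any reductive group action. Their theorem does not exclude a reduction, and to our knowledge the following problems have remained open:
\begin{enumerate}
\item[(P1)] Can SDIT be reduced in deterministic polynomial time to a null cone problem?
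\item[(P2)] Is there a complexity-theoretic obstacle to solving NCP for cubic forms or tensors that applies to every deterministic algorithm?
\end{enumerate}

We answer both questions affirmatively. From a division-free circuit with $m$ nodes and input $\xi$, we construct a cubic form $P_\xi$ in $O(m^3)$ variables, depending affinely on $\xi$. The form is unstable exactly when all outputs of the circuit vanish at $\xi$, and the same is true of the associated tensor (Theorem \ref{main}). No bound on the degree of the circuit is needed.

The variables of $P_\xi$ are grouped into blocks of dimension one or two. Coordinate changes inside the blocks are easy to analyze, and the issue is to rule out all other coordinate changes. This step can be phrased in the language of Li, L\'opez, Wang and Yao \cite{LLWY} for equilibrium problems on manifolds. They replace an equilibrium problem (EP) by the variational inequality problem (VIP) for the subdifferential of the bifunction on the diagonal, using convexity only along the geodesics that issue from the point being tested. In our setting this vector field is tangent to the submanifold $Q$ of block-diagonal matrices in a Hadamard manifold $M$. Solutions can therefore be passed along the chain
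$$\EP\mbox{ on }Q\ \Longrightarrow\ \VIP\mbox{ on }Q\ \Longrightarrow\ \VIP\mbox{ on }M\ \Longrightarrow\ \EP\mbox{ on }M.$$
The tangency is a block version of a known property of free supports \cite{DK,Franz}; see Remark \ref{credit}. The new ingredient is the form $P_\xi$, whose destabilizing coordinates are forced to evaluate the circuit.

It follows that identity testing for general circuits, and hence SDIT, reduces to NCP for cubic forms with coefficients in $\{0,\pm1\}$ (Theorem \ref{PIT}). Even polynomial-size certificates of instability would thus yield circuit lower bounds. Moreover, although ${\rm SING}_{N,r}$ is not a null cone, it is an affine section of one of polynomial dimension (Theorem \ref{section}).

Section 2 collects the background. Section 3 relates semistability to equilibrium problems and reduces it to the blocks. Section 4 constructs $P_\xi$ and proves the main theorem. Section 5 contains the applications.

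\section{Notations and preliminary results}

\subsection{Tensors, cubic forms and weightings}

A tensor is a trilinear form $T$ on $\IC^n$. Its entries in the standard basis are denoted by $T_{ijk}$, and $\|T\|^2:=\sum|T_{ijk}|^2$. For $g=(g_1,g_2,g_3)$ in $G_3:=\SL_n(\IC)^3$, put
$$T^g(v,v',v''):=T(g_1v,g_2v',g_3v'').$$
Given a subgroup $G\subseteq G_3$, we call $T$ {\it $G$-unstable} if $\inf_{g\in G}\|T^g\|=0$, and {\it $G$-semistable} otherwise.

A cubic form $P$ is identified with the symmetric tensor $T$ for which $P(v)=T(v,v,v)$. The action of $\SL_n$ on cubic forms is that of $G_1:=\{(g,g,g):g\in\SL_n(\IC)\}$. Suppose that the coordinates are partitioned into {\it blocks}, so that $\IC^n=\bigoplus_iV_i$. We write $G_0$ for the subgroup of block-diagonal elements of $G_1$.

\begin{definition}\label{weighting}
Let $T$ be a symmetric tensor on $\bigoplus_iV_i$.

{\rm (a)} The support of $T$ is the set of multisets $\{i,j,k\}$ such that $T$ does not vanish on $V_i\times V_j\times V_k$. We call $T$ free if no two distinct members of its support contain a common multiset of size two.

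{\rm (b)} A weighting $\omega$ consists of a basis of each block and a real weight for each basis vector. Its cost $\kappa(\omega)$ is the sum of all the weights. For a nonzero vector $v$ in a block, $\omega(v)$ is the largest weight of a basis vector that occurs in $v$.

{\rm (c)} A weighting is admissible for $T$ if, for all vectors $v,v',v''$ each lying in a block,
\begin{equation}\label{adm}
T(v,v',v'')\ne0\ \Longrightarrow\ \omega(v)+\omega(v')+\omega(v'')\ge0.
\end{equation}
\end{definition}

By multilinearity, it suffices to check \eqref{adm} on basis vectors. If a block is one-dimensional with coordinate $z$, we write $\omega(z)$ for its weight. For $v,v'\in\IC^2$, put $[v,v']:=v_1v_2'-v_2v_1'$.

\begin{lemma}\label{plane}
Let $\omega$ and $\omega'$ be weightings of the single block $\IC^2$, with weights $\alpha\le\beta$ and $\alpha'\le\beta'$ respectively. Put $\tau:=\alpha+\beta$.

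{\rm (i)} For each $v\ne0$ there is $v'$ with $[v,v']\ne0$ and $\omega(v)+\omega(v')=\tau$.

{\rm (ii)} Let $\zeta\in\IR$, and suppose that $\omega(v)+\omega'(v')+\zeta\ge0$ whenever $[v,v']\ne0$. Then
$$\alpha+\beta'+\zeta\ge0\quad\mbox{and}\quad\beta+\alpha'+\zeta\ge0.$$
If $\zeta=0$ and both are equalities, then $\omega'(v)=\omega(v)-\tau$ for all $v\ne0$.
\end{lemma}

\begin{proof}
Let $b$ and $b'$ be the basis vectors of weights $\alpha$ and $\alpha'$. The function $\omega$ equals $\alpha$ on the multiples of $b$ and $\beta$ elsewhere. For (i), take $v'=b$ if $v\notin\IC b$, and take the other basis vector if $v\in\IC b$.

The inequalities in (ii) follow by pairing $b$, respectively $b'$, with any vector independent of it. In the equality case, $\alpha'=\alpha-\tau$ and $\beta'=\beta-\tau$. If $\alpha=\beta$, both functions are constant and we are done. Otherwise $\alpha+\alpha'=\alpha-\beta<0$, which forces $[b,b']=0$. The two functions then take their smaller values on the same line.
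\end{proof}

We shall use the Hilbert--Mumford criterion \cite{MFK}: if zero lies in the closure of the orbit of a vector under a complex reductive group, then an algebraic one-parameter subgroup drives that vector to zero.

Let $T\ne0$ and $h\in G_3$. Let $D=(D_1,D_2,D_3)$ be a nonzero triple of real traceless diagonal matrices, and let $\|D\|$ be its Euclidean norm. Define the slope
\begin{equation}\label{slope}
\gamma(h,D):=\frac{1}{\|D\|}\min\big\{(D_1)_{ii}+(D_2)_{jj}+(D_3)_{kk}:\ (T^h)_{ijk}\ne0\big\}.
\end{equation}

\begin{lemma}\label{HM}
Let $T\ne0$.

{\rm (i)} If $T$ is $G_3$-unstable, then $\gamma(h,D)>0$ for some pair $(h,D)$.

{\rm (ii)} A symmetric $T$ is $G_0$-unstable if and only if it has an admissible weighting of negative cost.
\end{lemma}

\begin{proof}
For (i), diagonalize the one-parameter subgroup given by the criterion.

A one-parameter subgroup of $G_0$ can be diagonalized block by block. If it drives $T$ to zero, it gives a weighting of cost zero in which the sum in \eqref{adm} is at least $1$. Subtracting $1/3$ from every weight gives an admissible weighting of negative cost.

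Conversely, let $\omega$ be admissible with cost $\kappa<0$. Let $h_0$ be the block-diagonal matrix of its basis vectors, rescaled to have determinant one. Let $D_0$ be the traceless diagonal matrix of the weights increased by $-\kappa/n$. Every sum in \eqref{adm} is now at least $-3\kappa/n>0$. Hence $T^{(g,g,g)}\to0$ along $g=h_0e^{-tD_0}$ as $t\to\infty$.
\end{proof}

\subsection{The manifold of positive definite matrices}

Let $\mathcal P$ be the set of positive definite Hermitian $n\times n$ matrices of determinant one, with the metric $\langle U,U\rangle_X={\rm tr}(X^{-1}UX^{-1}U)$. Then $M:=\mathcal P^3$ is a Hadamard manifold (cf.\ \cite[Chapter II.10]{BH}), and we denote its distance by $\dd$.

Each $x\in M$ has the form $(g_\ell g_\ell^*)_{\ell=1}^3$ with $g\in G_3$. The geodesics issuing from $x$ are
\begin{equation}\label{geo}
x(t)=\big(g_\ell e^{tH_\ell}g_\ell^*\big)_{\ell=1}^3,
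\end{equation}
where $H=(H_1,H_2,H_3)$ is a triple of traceless Hermitian matrices. The speed of \eqref{geo} is the Euclidean norm $\|H\|$. Once $g$ is chosen, we identify the tangent space at $x$ with the space of such triples.

Given a partition into blocks, put
$$Q:=\{(X,X,X):X\in\mathcal P\mbox{ is block-diagonal}\}.$$
This is a closed, totally geodesic, convex submanifold of $M$. For $x\in Q$ we always choose $g\in G_0$. The tangent space of $Q$ at $x$ then consists of the triples $(H_0,H_0,H_0)$ with $H_0$ block-diagonal.

\subsection{Circuits and identity testing}

A {\it circuit} has nodes $1,\dots,m$. The first $d\ge1$ nodes are inputs. Each node $c>d$ is a gate, with an operation $\circ_c\in\{+,-,\times\}$ and operands $l(c),r(c)<c$. A nonempty set $O$ of gates is marked as the set of outputs. At $\xi\in\IC^d$, the values of the nodes are
$$a_c:=\xi_c\quad(c\le d),\qquad a_c:=a_{l(c)}\circ_ca_{r(c)}\quad(c>d).$$

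The problem ACIT asks whether a circuit with one output, whose inputs are indeterminates and the constant $1$, computes the zero polynomial. Its special case without indeterminates is called EquSLP. Determinants have division-free circuits that can be constructed in polynomial time \cite{Berk}, so SDIT for integer matrices reduces to ACIT. We need the following two results.

\begin{proposition}\label{known}
{\rm (i) \cite[Section 2]{ABKM}} ACIT reduces to EquSLP by a deterministic polynomial-time many-one reduction.

{\rm (ii) \cite{KI}} If ACIT belongs to {\rm NP}, then either ${\rm NEXP}\not\subseteq{\rm P/poly}$ or the permanent has no polynomial-size arithmetic circuits over the integers.
\end{proposition}

\section{Equilibrium problem for a tensor}

In this section $T$ is a nonzero tensor. Its Kempf--Ness function is
$$f(x):=\log\|T^g\|^2\quad\mbox{for }x=(g_\ell g_\ell^*)_\ell\in M.$$
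It is well defined because the norm is unitarily invariant. For $\varepsilon>0$, consider the bifunction
$$F_\varepsilon(x,y):=f(y)-f(x)+\varepsilon\,\dd(x,y).$$
For $C\in\{Q,M\}$, let $\EP(F_\varepsilon,C)$ be the set of points $x\in C$ such that $F_\varepsilon(x,y)\ge0$ for all $y\in C$.

Following \cite{LLWY}, put $A_\varepsilon(x):=\partial F_\varepsilon(x,\cdot)(x)$. Let $\VIP(A_\varepsilon,C)$ be the set of points $x\in C$ for which some $a\in A_\varepsilon(x)$ satisfies $\langle a,\exp_x^{-1}y\rangle\ge0$ for all $y\in C$.

\subsection{Properties of the bifunction}

For $S=T^g$, define a Hermitian matrix $\rho_1$ of trace one by
$$v^*\rho_1v=\|S(v,\cdot,\cdot)\|^2/\|S\|^2.$$
Define $\rho_2$ and $\rho_3$ in the same way from the other two arguments.

\begin{proposition}\label{bif}
{\rm (i)} The gradient of $f$ is $\nabla f(x)=(\rho_\ell-I_n/n)_{\ell=1}^3$.

{\rm (ii)} Along the geodesic \eqref{geo}, the function $t\mapsto F_\varepsilon(x,x(t))$ is convex on $[0,\infty)$, and its right derivative at zero is $\langle\nabla f(x),H\rangle+\varepsilon\|H\|$. Thus $A_\varepsilon(x)$ is the closed ball of radius $\varepsilon$ about $\nabla f(x)$.

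{\rm (iii)} If $T$ is symmetric and free, then $\nabla f(x)$ is tangent to $Q$ at every $x\in Q$.
\end{proposition}

\begin{proof}
Choose orthonormal eigenbases $(v_i)$, $(v_j')$, $(v_k'')$ of $H_1,H_2,H_3$, with eigenvalues $\eta_i,\eta_j',\eta_k''$. Then
\begin{equation}\label{lse}
f(x(t))=\log\sum_{i,j,k}|S(v_i,v'_j,v''_k)|^2\,e^{t(\eta_i+\eta'_j+\eta''_k)}.
\end{equation}
This function of $t$ is convex, and its derivative at zero is $\sum_\ell{\rm tr}(\rho_\ell H_\ell)$. Since $\dd(x,x(t))=t\|H\|$ for $t\ge0$, assertions (i) and (ii) follow.

For (iii), let $g\in G_0$. The tensor $S$ is symmetric, so $\rho_1=\rho_2=\rho_3$, and it has the same support as $T$. Take $v\in V_i$ and $v'\in V_{i'}$ with $i\ne i'$. For any $j,k$, freeness shows that at least one of $S(v,\cdot,\cdot)$ and $S(v',\cdot,\cdot)$ vanishes on $V_j\times V_k$. These two bilinear forms are therefore orthogonal, so $\rho_1$ is block-diagonal.
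\end{proof}

\subsection{Passing between EP and VIP}

The first equivalence below is an instance of \cite[Section 3.2]{LLWY}. We include its short proof.

\begin{proposition}\label{EPVIP}
Let $C\in\{Q,M\}$ and $x\in C$, and let $\pi_x$ be the orthogonal projection onto the tangent space of $C$ at $x$. Then
$$x\in\EP(F_\varepsilon,C)\iff x\in\VIP(A_\varepsilon,C)\iff\|\pi_x\nabla f(x)\|\le\varepsilon.$$
\end{proposition}

\begin{proof}
The set $C$ is the union of the rays \eqref{geo} with $H$ tangent to $C$. A convex function on $[0,\infty)$ that vanishes at zero is nonnegative if and only if its right derivative at zero is nonnegative. By Proposition \ref{bif}(ii), the first condition therefore says that $\langle\nabla f(x),H\rangle+\varepsilon\|H\|\ge0$ for all such $H$. This is the third condition.

The vectors $\exp_x^{-1}y$, $y\in C$, fill a linear space. So the second condition says that the ball $A_\varepsilon(x)$ contains a vector orthogonal to that space. This is again the third condition.
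\end{proof}

Together with Proposition \ref{bif}(iii), this gives the following transfer of solutions.

\begin{corollary}\label{transfer}
If $T$ is symmetric and free, then $\EP(F_\varepsilon,Q)\subseteq\EP(F_\varepsilon,M)$.
\end{corollary}

\subsection{Existence of solutions and semistability}

Put
$$\mu(T):=\inf_{x\in M}\|\nabla f(x)\|.$$
By Proposition \ref{EPVIP}, $\mu(T)$ is the infimum of those $\varepsilon$ for which $\EP(F_\varepsilon,M)\ne\emptyset$.

\begin{proposition}\label{exist}
{\rm (i)} If $f$ is bounded below on $Q$, then $\EP(F_\varepsilon,Q)\ne\emptyset$ for all $\varepsilon>0$.

{\rm (ii)} $\mu(T)\ge\gamma(h,D)$ for every pair $(h,D)$ as in \eqref{slope}.
\end{proposition}

\begin{proof}
(i) This is the finite-dimensional case of Ekeland's principle. Fix $x_0\in Q$. The function $f+\varepsilon\,\dd(x_0,\cdot)$ is continuous and coercive on $Q$, so it has a minimizer $x$. For $y\in Q$,
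$$f(y)-f(x)\ge\varepsilon\big(\dd(x_0,x)-\dd(x_0,y)\big)\ge-\varepsilon\,\dd(x,y).$$

(ii) Write $\gamma=\gamma(h,D)$ and $y(t):=(h_\ell e^{-tD_\ell}h_\ell^*)_\ell$. By \eqref{lse}, we have $f(y(t))\le f(y(0))-t\gamma\|D\|$ for $t\ge0$. If $x\in\EP(F_\varepsilon,M)$, then
$$0\le F_\varepsilon(x,y(t))\le F_\varepsilon(x,y(0))+t(\varepsilon-\gamma)\|D\|\quad\mbox{for all }t\ge0.$$
Hence $\varepsilon\ge\gamma$.
\end{proof}

\begin{theorem}\label{blocks}
For a nonzero free symmetric tensor $T$, the following are equivalent:

{\rm (a)} Every admissible weighting has nonnegative cost.

{\rm (b)} $\EP(F_\varepsilon,Q)\ne\emptyset$ for all $\varepsilon>0$.

{\rm (c)} $\mu(T)=0$.

{\rm (d)} $T$ is $G_3$-semistable.

{\rm (e)} $T$ is $G_1$-semistable.
\end{theorem}

\begin{proof}
Under (a), Lemma \ref{HM}(ii) shows that $f$ is bounded below on $Q$, so Proposition \ref{exist}(i) gives (b). Corollary \ref{transfer} gives (b)$\Rightarrow$(c). Lemma \ref{HM}(i) and Proposition \ref{exist}(ii) give (c)$\Rightarrow$(d). Finally, (d)$\Rightarrow$(e)$\Rightarrow$(a) follows from $G_0\subseteq G_1\subseteq G_3$ and Lemma \ref{HM}(ii).
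\end{proof}

\begin{remark}\label{credit}
{\rm When all blocks are one-dimensional, Theorem \ref{blocks} is the familiar reduction to a torus for vectors with free support. That idea goes back to Dadok and Kac \cite{DK} and Franz \cite{Franz}, and it is used in \cite{DM,FR}. In that case (a) is a linear program. The two-dimensional blocks below allow a weighting to select points of the projective line, and these points will carry the computation. Freeness cannot be omitted: the form $(z_1+z_2)^3$ is unstable, but it satisfies (a) for the blocks $z_1$ and $z_2$.}
\end{remark}

\section{The cubic form of a circuit}

Fix a circuit with $m$ nodes and an input $\xi\in\IC^d$.

\subsection{Construction}

As in von Staudt's classical constructions, a number $a$ is represented by a point of the projective line, namely the one spanned by $e(a):=(1,a)$. Define bilinear maps on $\IC^2$ by
$$B_\pm(v,v'):=(v_1v_1',\ v_2v_1'\pm v_1v_2'),\qquad B_\times(v,v'):=(v_1v_1',\ v_2v_2').$$
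For a gate $c$, write $B_c$ for the map that belongs to $\circ_c$. Then
\begin{equation}\label{gate}
B_c\big(e(a_{l(c)}),e(a_{r(c)})\big)=e(a_c).
\end{equation}

Put $k:=2m+1$, $J:=\{0,\dots,2m\}$ and $I:=\{1,\dots,d\}\cup O$. For $c\in I$, let $\theta_c:=\xi_c$ if $c$ is an input and $\theta_c:=0$ if $c$ is an output. We introduce the following blocks:
\begin{itemize}
\item vector variables $u_{c,i},w_{c,i}\in\IC^2$, for $1\le c\le m$ and $i\in J$;
\item scalar variables $z_{c,i,j}$, for $1\le c\le m$ and $i,j\in J$;
\item scalar variables $p$, $q$, $o$, and $o_c$ for $c\in I$.
\end{itemize}
Their total dimension is $n_0=m(4k+k^2)+3+|I|$. On these blocks, define
\begin{align}
P^0_\xi:={}&\sum_{c=1}^m\sum_{i,j\in J}\big([u_{c,i},w_{c,j}]\,z_{c,i,j}+z_{c,i,j}^3\big)\label{T1}\\
&+pqo+o^3+\sum_{c=1}^m[w_{c,0},w_{c,1}]\,p\label{T2}\\
&+\sum_{c\in I}\big([e(\theta_c),w_{c,2}]\,q\,o_c+o_c^3\big)\label{T3}\\
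&+\sum_{c>d}\big[B_c(u_{l(c),2c-1},u_{r(c),2c}),\,u_{c,0}\big].\label{T4}
\end{align}
Informally, \eqref{T1} makes the vector blocks of one node copies of each other, and \eqref{T2} bounds their weights. The terms \eqref{T3} prescribe the inputs and outputs, and \eqref{T4} performs the gates.

Next, put $L:=2n_0$. Introduce further scalar blocks $y$, $o'$ and $y_{b,\nu}$, for $b=1,2,3$ and $1\le\nu\le L$. With the convention $y_{b,0}:=y$, set
\begin{equation}\label{R}
R:=p\,y\,o'+(o')^3+\sum_{b=1}^3\sum_{\nu=1}^Ly_{b,\nu-1}\,y_{b,\nu}^2,\qquad P_\xi:=P_\xi^0+R.
\end{equation}
The role of $R$ is to give an exponentially small reward for making $\omega(p)$ positive. Chains of weights that halve at each step also underlie the bounds of \cite{DM,FR}.

The form $P_\xi$ has $n=7n_0+2=O(m^3)$ variables, and we denote its symmetric tensor by $T_\xi$. Each displayed term has its own multidegree in the blocks. A weighting is therefore admissible for $T_\xi$ exactly when it is admissible for every term.

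\begin{lemma}\label{free}
The tensor $T_\xi$ is free.
\end{lemma}

\begin{proof}
The indices in \eqref{T4} ensure that each block $u_{c,i}$ occurs in at most one gate term, even when $l(c)=r(c)$. Inspection of \eqref{T1}--\eqref{R} then shows that two distinct terms have at most one block in common. Moreover, each block occurs with degree at least two in at most one term. Hence no two terms share a multiset of size two.
\end{proof}

\subsection{Admissible weightings}

\begin{proposition}\label{zero}
Let $\omega$ be a weighting of the blocks of $P^0_\xi$ that is admissible for $P^0_\xi$, and put $s:=\omega(p)$.

{\rm (i)} $\kappa(\omega)\ge0$.

{\rm (ii)} If $\kappa(\omega)=0$ and $s>0$, then $a_c=0$ for all $c\in O$.
\end{proposition}

\begin{proof}
Let $\alpha_{c,i}\le\beta_{c,i}$ be the weights of the block $u_{c,i}$, and let $\alpha'_{c,j}\le\beta'_{c,j}$ be those of $w_{c,j}$. Put $\zeta_{c,i,j}:=\omega(z_{c,i,j})$. Applying Lemma \ref{plane}(ii) to \eqref{T1}, and using the cubes there, we obtain
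\begin{equation}\label{I1}
\alpha_{c,i}+\beta'_{c,j}+\zeta_{c,i,j}\ge0,\qquad \beta_{c,i}+\alpha'_{c,j}+\zeta_{c,i,j}\ge0,\qquad\zeta_{c,i,j}\ge0.
\end{equation}
The terms $pqo$ and $o_c^3$ give
\begin{equation}\label{I2}
\omega(p)+\omega(q)+\omega(o)\ge0,\qquad\omega(o_c)\ge0\quad(c\in I).
\end{equation}
Multiply the three inequalities \eqref{I1} by $1/k$, $1/k$ and $1-2/k$ respectively, sum over $c,i,j$, and add the inequalities \eqref{I2}. Every weight receives the coefficient one, so the result is $\kappa(\omega)\ge0$. This proves (i).

Now assume that $\kappa(\omega)=0$ and $s>0$. All the multipliers above are positive, so \eqref{I1} and \eqref{I2} hold with equality. The term $o^3$ gives $\omega(o)\ge0$, and hence
\begin{equation}\label{q}
\omega(q)\le-s,\qquad\omega(o_c)=0\quad(c\in I).
\end{equation}
Fix a node $c$. By the equalities in \eqref{I1}, the blocks $u_{c,i}$, $i\in J$, all have the same two weights; let $\tau_c$ be their sum. The equality case of Lemma \ref{plane}(ii) applies to every pair $(i,j)$. Consequently all the blocks $u_{c,i}$ carry one and the same weight function $\omega_c$ on $\IC^2\setminus\{0\}$, and all the blocks $w_{c,j}$ carry $\omega_c-\tau_c$.

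By Lemma \ref{plane}(i), there are independent vectors $v,v'$ with $\omega_c(v)+\omega_c(v')=\tau_c$. Evaluating the term $[w_{c,0},w_{c,1}]p$ on them gives $\tau_c-2\tau_c+s\ge0$. Thus
\begin{equation}\label{trace}
\tau_c\le s.
\end{equation}

Let $c\in I$. Choose $v$ with $[e(\theta_c),v]\ne0$ and $\omega_c(v)=\tau_c-\omega_c(e(\theta_c))$. Evaluating \eqref{T3} at $w_{c,2}=v$ gives $-\omega_c(e(\theta_c))+\omega(q)+\omega(o_c)\ge0$. By \eqref{q},
\begin{equation}\label{pin}
\omega_c(e(\theta_c))\le-s\quad\mbox{for all }c\in I.
\end{equation}

We claim that
\begin{equation}\label{claim}
\omega_c(e(a_c))\le-s\quad\mbox{for every node }c.
\end{equation}
For inputs this is \eqref{pin}. Let $c$ be a gate, and assume \eqref{claim} for its operands. Evaluate its term in \eqref{T4} at $e(a_{l(c)})$, $e(a_{r(c)})$ and a vector $v$. By \eqref{gate}, the value is $[e(a_c),v]$. Admissibility therefore gives
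\begin{equation}\label{step}
\omega_c(v)\ge2s\quad\mbox{whenever }[e(a_c),v]\ne0.
\end{equation}
By Lemma \ref{plane}(i), one such $v$ satisfies $\omega_c(v)=\tau_c-\omega_c(e(a_c))$. Using \eqref{trace}, we get $\omega_c(e(a_c))\le\tau_c-2s\le-s$. This proves \eqref{claim} by induction, and it shows that \eqref{step} holds for every gate.

Finally, suppose that $a_c\ne0$ for some $c\in O$. Then $[e(a_c),e(0)]\ne0$, so \eqref{step} gives $\omega_c(e(0))\ge2s$. This contradicts \eqref{pin}, because $\theta_c=0$ and $s>0$.
\end{proof}

The next lemma makes Proposition \ref{zero} quantitative. Its constant does not depend on the values $a_c$, which may have exponentially many digits.

\begin{lemma}\label{LP}
Suppose that $a_c\ne0$ for some $c\in O$. Then every admissible weighting $\omega$ for $P^0_\xi$ satisfies $\kappa(\omega)\ge2^{-L}\omega(p)$.
\end{lemma}

\begin{proof}
If $\omega(p)\le0$, this follows from Proposition \ref{zero}(i). Otherwise we may rescale the weights so that $\omega(p)=1$.

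Keep the bases of $\omega$ fixed and let the $n_0$ weights vary. Admissibility is then a finite system of homogeneous linear inequalities, each saying that a sum of three weights is nonnegative. Its rows are integer vectors of Euclidean norm at most $3$. Minimize the cost subject to this system and to the condition that $p$ has weight one. This linear program is feasible and bounded below, so the minimum is attained. By Proposition \ref{zero}, the minimum is positive.

The minimum is attained on a minimal face of the feasible polyhedron, and such a face is the solution set of a subsystem of equations \cite[Chapter 8]{Sch}. Setting free variables equal to zero, we obtain a minimizer that is determined by a nonsingular square submatrix and an integer right-hand side. By Hadamard's inequality, the determinant $\Delta$ of that submatrix satisfies $|\Delta|\le3^{n_0}$. By Cramer's rule, the minimum is an integer multiple of $1/\Delta$. Therefore $\kappa(\omega)\ge3^{-n_0}\ge2^{-L}$.
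\end{proof}

\begin{lemma}\label{reward}
For a weighting $\omega$, let $\kappa_R$ be the sum of the weights of $y$, $o'$ and all $y_{b,\nu}$ with $\nu\ge1$. If $\omega$ is admissible for $R$, then $\kappa_R\ge-2^{-L}\omega(p)$. The choice
\begin{equation}\label{chain}
\omega(o')=0,\qquad\omega(y_{b,\nu})=-(-1/2)^\nu\,\omega(p)\quad(0\le\nu\le L)
\end{equation}
is admissible for $R$ and gives equality.
\end{lemma}

\begin{proof}
Put $\lambda_\nu:=\big(1-(-1/2)^{L+1-\nu}\big)/3$ for $1\le\nu\le L+1$. These numbers are nonnegative and satisfy
$$\lambda_{L+1}=0,\qquad2\lambda_\nu+\lambda_{\nu+1}=1,\qquad3\lambda_1=1-2^{-L},$$
where the last identity uses that $L$ is even. Multiply each inequality $\omega(y_{b,\nu-1})+2\omega(y_{b,\nu})\ge0$ by $\lambda_\nu$, and sum over $b$ and $\nu$. This gives
$$(1-2^{-L})\,\omega(y)+\sum_{b=1}^3\sum_{\nu=1}^L\omega(y_{b,\nu})\ge0.$$
The first two terms of $R$ give $\omega(y)\ge-\omega(p)-\omega(o')$ and $\omega(o')\ge0$. Hence
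$$\kappa_R\ge2^{-L}\omega(y)+\omega(o')\ge-2^{-L}\omega(p)+(1-2^{-L})\,\omega(o')\ge-2^{-L}\omega(p).$$
Under \eqref{chain} every term of $R$ has weight zero, so all these inequalities are equalities.
\end{proof}

\subsection{Instability of the form}

We can now prove the main result.

\begin{theorem}\label{main}
From a circuit with $m$ nodes and $d$ inputs one can construct, in deterministic polynomial time, a family $(P_\xi)_{\xi\in\IC^d}$ of cubic forms in $n=O(m^3)$ variables. Each coefficient of $P_\xi$ is $0$, $\pm1$ or $-\xi_c$ for some $c$. For every $\xi\in\IC^d$, the following are equivalent:

{\rm (a)} All outputs of the circuit vanish at $\xi$.

{\rm (b)} $P_\xi$ lies in the null cone of $\SL_n$ acting on cubic forms.

{\rm (c)} $T_\xi$ lies in the null cone of $\SL_n^3$ acting on tensors.

Moreover, $\mu(T_\xi)\ge2^{-n}$ if these conditions hold, and $\mu(T_\xi)=0$ otherwise.
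\end{theorem}

\begin{proof}
The statements on the construction and on the coefficients are read off from \eqref{T1}--\eqref{R}. By Lemma \ref{free}, Theorem \ref{blocks} applies to $T_\xi$.

Suppose that (a) fails, and let $\omega$ be admissible for $T_\xi$. By Lemma \ref{LP}, the blocks of $P_\xi^0$ contribute at least $2^{-L}\omega(p)$ to the cost. By Lemma \ref{reward}, the remaining blocks contribute at least $-2^{-L}\omega(p)$. Thus $\kappa(\omega)\ge0$. Theorem \ref{blocks} shows that (b) and (c) fail and that $\mu(T_\xi)=0$.

Suppose now that (a) holds, so that $a_c=\theta_c$ for all $c\in I$. In every vector block of node $c$, take the basis $e(a_c),(0,1)$. Give these two vectors the weights $-1,2$ in the blocks $u_{c,i}$, and the weights $-2,1$ in the blocks $w_{c,j}$. Put $\omega(p)=1$ and $\omega(q)=-1$, and give weight zero to $o$, to all $o_c$ and to all $z_{c,i,j}$. Weight the remaining blocks by \eqref{chain}.

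In each term of $P^0_\xi$, a triple of basis vectors can have a negative sum of weights only if the term contains vector blocks and each of them is evaluated at its first basis vector. On such a triple the term vanishes:
\begin{itemize}
\item in \eqref{T1} and \eqref{T2}, because $[e(a_c),e(a_c)]=0$;
\item in \eqref{T3}, because $\theta_c=a_c$;
\item in \eqref{T4}, by \eqref{gate}.
\end{itemize}
So $\omega$ is admissible for $T_\xi$. The blocks of $P^0_\xi$ have total weight zero, and Lemma \ref{reward} gives $\kappa(\omega)=-2^{-L}<0$. Theorem \ref{blocks} yields (b) and (c).

It remains to bound $\mu(T_\xi)$. Take $h_0$ and $D_0$ as in the proof of Lemma \ref{HM}(ii), and put $h:=(h_0,h_0,h_0)$ and $D:=(D_0,D_0,D_0)$. All weights of $\omega$ have absolute value at most $2$, and the diagonal of $D_0$ is their orthogonal projection onto the vectors with zero sum. Hence $\|D\|\le2\sqrt{3n}$. By Proposition \ref{exist}(ii),
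$$\mu(T_\xi)\ge\gamma(h,D)\ge\frac{3\cdot2^{-L}}{2n\sqrt{3n}}\ge2^{-n}.$$
The last step uses $L<n/3$ and $n>100$.
\end{proof}

\begin{example}
{\rm Take the circuit that computes $\xi^{2^j}-1$ by repeated squaring, with a second input fixed at $1$. The forms $P_\xi$ make up an affine line in the space of cubic forms in $O(j^3)$ variables, and this line meets the null cone in exactly $2^j$ points. A homogeneous invariant of positive degree vanishes on the null cone. If it is not identically zero on the line, its degree is therefore at least $2^j$. This recovers a weaker form of the degree bound of \cite{DM}.}
\end{example}

\section{Applications}

We apply Theorem \ref{main} first to identity testing, and then to two other invariants of a tensor.

\subsection{Identity testing}

The following theorem answers (P1) and (P2).

\begin{theorem}\label{PIT}
Consider the null cone problem for cubic forms with coefficients in $\{0,\pm1\}$, and the null cone problem for tensors with entries in $\{0,\pm1,2,6\}$.

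{\rm (i)} Both ACIT and SDIT reduce to each of these problems by deterministic polynomial-time many-one reductions.

{\rm (ii)} If either problem belongs to {\rm NP}, and in particular if it belongs to {\rm P}, then either ${\rm NEXP}\not\subseteq{\rm P/poly}$ or the permanent has no polynomial-size arithmetic circuits over the integers.
\end{theorem}

\begin{proof}
Apply Theorem \ref{main} to an instance of EquSLP, so that $d=1$ and $\xi=1$. The form $P_\xi$ has coefficients in $\{0,\pm1\}$, and the tensor $6T_\xi$ has entries in $\{0,\pm1,2,6\}$. Each is unstable exactly when the output is zero. Now (i) follows from Proposition \ref{known}(i) and the reduction of SDIT to ACIT. Since NP is closed under these reductions, (ii) follows from Proposition \ref{known}(ii).
\end{proof}

\begin{remark}
{\rm The Hilbert--Mumford criterion offers a natural certificate of instability, namely a basis together with weights. By Theorem \ref{PIT}(ii), a polynomial bound on the bit size of such certificates would already prove circuit lower bounds.}
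\end{remark}

The next result is the geometric counterpart of Theorem \ref{PIT}, and it complements the theorem of \cite{MW}.

\begin{theorem}\label{section}
For all $N$ and $r$, there is an injective affine map from $(\IC^{N\times N})^r$ to the space of cubic forms in $(Nr)^{O(1)}$ variables under which the preimage of the null cone is ${\rm SING}_{N,r}$.
\end{theorem}

\begin{proof}
Write $\delta_t(A):=\det(\sum_jt_jA_j)$ and $Z:={\rm SING}_{N,r}$. We use the standard dimension argument for hitting sets (cf.\ \cite{HS}).

Start with $Z_0:=(\IC^{N\times N})^r$. Given $Z_i\supseteq Z$, pick a point outside $Z$ in each irreducible component of $Z_i$ that is not contained in $Z$. There are finitely many such points, so some $t\in\IC^r$ makes $\delta_t$ nonzero at all of them. Put $Z_{i+1}:=Z_i\cap\{\delta_t=0\}$. Each step lowers the largest dimension of a component not contained in $Z$. Hence $Z$ is the common zero set of at most $rN^2+1$ polynomials $\delta_t$.

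By \cite{Berk}, these polynomials are the outputs of a circuit of size $(Nr)^{O(1)}$. Its inputs are the entries of $A$, the chosen vectors $t$, and the constant $1$. Apply Theorem \ref{main}, and fix all inputs other than the entries of $A$. The resulting affine map is injective, because each entry of $A$ occurs, up to sign, as a coefficient in \eqref{T3}.
\end{proof}

\subsection{Moment polytopes and asymptotic slice rank}

The moment polytope $\Pi(T)$ is the closure of the set of triples of ordered spectra of $(\rho_1,\rho_2,\rho_3)$, as $g$ ranges over $G_3$. By Proposition \ref{bif}(i), $\mu(T)$ is the distance to $\Pi(T)$ from the uniform point, all of whose coordinates equal $1/n$.

Christandl, Vrana and Zuiddam \cite{CVZ} proved that the asymptotic slice rank of $T$ equals
$$\max_{(\sigma_1,\sigma_2,\sigma_3)\in\Pi(T)}\ \min_\ell\,2^{{\rm H}(\sigma_\ell)},$$
where ${\rm H}$ is the Shannon entropy. This number is $n$ exactly when $\mu(T)=0$. The last assertion of Theorem \ref{main}, applied as in the proof of Theorem \ref{PIT}, therefore gives the following.

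\begin{corollary}
A deterministic polynomial-time algorithm for any one of the following tasks, on integer tensors of format $n\times n\times n$, would place ACIT in {\rm P}:

{\rm (i)} deciding whether the uniform point lies in $\Pi(T)$;

{\rm (ii)} computing $\mu(T)$ to within $2^{-n-2}$;

{\rm (iii)} deciding whether the asymptotic slice rank of $T$ equals $n$.
\end{corollary}

\begin{remark}
{\rm Since ACIT has a randomized polynomial-time algorithm, our results do not exclude polynomial-time algorithms for these problems. They show that a deterministic one would derandomize identity testing for general circuits. We do not determine whether NCP for tensors has a randomized polynomial-time algorithm, or whether it is NP-hard.}
\end{remark}

\end{document}
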